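# All-or-nothing phase transitions for the information in low-degree statistics of a sparse spiked matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the information that low-degree polynomials of a noisy matrix carry about a sparse rank-one spike. Known low-degree lower bounds control the mean-square error of a polynomial itself. They leave open that its sign, or some other function of several polynomials, beats approximate message passing (AMP). We exclude this. Any polynomials whose number and degree are at most a small power of the dimension reveal no more about an entry of the spike than the scalar gaussian channel of state evolution. This holds even if they are read to infinite precision and processed with unlimited computing power. In the sparse limit they reveal nothing up to the AMP threshold, with the sharp constants $1/e$ for Bernoulli signals and $1$ for Bernoulli-Rademacher signals. The method also applies to every testing problem with a gaussian null: a bounded low-degree likelihood ratio rules out polynomial threshold tests, with only a polynomial loss in the degree. In particular, $\mathrm{poly}(d/\epsilon)$-wise independent gaussians $\epsilon$-fool threshold functions of degree $d$. The best earlier bound known to us is doubly exponential in $d$.

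## 1 Introduction and setting

Many high-dimensional estimation problems have a range of signal strengths in which the signal is determined by the data, yet no efficient algorithm is known to find it. Sparse matrix estimation is an extreme case. Barbier, Macris and Rush [1] showed that both the minimum mean-square error (MMSE) and the error of AMP jump from their largest value to zero, at thresholds whose ratio diverges. The question behind their work is whether the second threshold is a feature of one algorithm or of the problem.

The main evidence for the latter answer is that low-degree polynomials do no better than AMP. This evidence has a gap. The second moment of a polynomial can be dominated by rare events. A polynomial with negligible correlation with the signal may therefore still have an informative sign, and a ratio of two such polynomials may be an excellent estimator. Algorithms threshold and normalize all the time. In this work we close this gap for gaussian noise.

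**Setting:** We use the sparse spiked Wigner model of [1]. The signal $X\in\mathbb R^n$ has i.i.d. entries with law $\rho_np_X+(1-\rho_n)\delta_0$. The law $p_X$ is fixed, is supported in $[-b,b]$ and has second moment $1$. One observes

$$W=\sqrt{\lambda_n/n}\;XX^\top+Z, \tag{1}$$

where $Z$ is symmetric with independent entries $Z_{ij}\sim\mathcal N(0,1)$ for $i<j$ and $Z_{ii}\sim\mathcal N(0,2)$. Our lower bounds hold a fortiori if the diagonal is hidden, as in [1]. We work on the scale of the AMP transition and write

$$\lambda_n=w\rho_n^{-2}\quad(w>0\text{ fixed}),\qquad \sigma_n=\rho_n\sqrt n .$$

The Bernoulli prior is $p_X=\delta_1$, and the Bernoulli-Rademacher prior is $p_X=\frac12(\delta_{-1}+\delta_1)$.

An *$(s,d)$-statistic* is a map $p=(p_1,\dots,p_s)$ whose components are real polynomials of degree at most $d$ in the data. The coefficients are arbitrary, and no symmetry is assumed.

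**Some background and related work:** The phase diagram of (1) was predicted in [2]. The statistical all-or-nothing transition of [1] was extended to all sub-linear sparsities in [3]. The constant $1/e$ for message passing goes back to [4, 5].

The low-degree method was developed for testing [6, 7] and then for estimation [8]. For a fixed prior, AMP has the best error among polynomials of constant degree [9], of degree $o(n^{1/60})$ [10], and, by the work of Fu, Jones, Sohn and Wein, of degree $o(n)$ [11]. Sohn and Wein [12] obtained the constant $1/e$ in the sparse Bernoulli case. In all these results the estimator is the polynomial itself.

Whether such bounds rule out even the thresholding of one polynomial is a basic question about the method, see [7, 13]. One cannot simply appeal to the general low-degree conjecture, whose polynomial-time form is false [14]. We know of two closely related results:

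- Hsieh, Kane, Kothari, Li, Mohanty and Tiegel [15] treat noisy permutation-invariant distributions. For gaussian vectors they handle symmetric polynomials of degree $O(\ln n/\ln\ln n)$, and for gaussian matrices they handle subgraph statistics of constant size.
- Diakonikolas, Kane, Liu and Pittas [16] rule out threshold tests for the particular problem of non-gaussian component analysis.

The special case where the moments match exactly is a known problem in pseudorandomness. Degree two is treated in [17]. For degree $d$, Kane [18] proved that $O_d(\epsilon^{-2^{O(d)}})$-wise independence suffices. Polynomial bounds are known for normalized sums of many independent copies of such a vector [19, 20], but planted models do not have that form.

**Our contributions:** We prove two results.

- **AMP is optimal among all functions of low-degree statistics** (theorem 1 and corollary 1). This holds for every bounded $p_X$, for fixed $\rho_n$, and for vanishing $\rho_n$ down to $n^{-1/2}\mathrm{polylog}(n)$.
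- **Low-degree lower bounds imply lower bounds for threshold tests** (theorem 2). This holds for every distribution tested against a standard gaussian, without symmetry or added noise.

Both rest on a way to divide by a polynomial. Suppose $V\ge1$ is a polynomial whose derivatives are controlled by $V$ itself. We approximate $V^{-1/4}$ by a low-degree polynomial $k$ under the gaussian measure, with exponentially small error. The quality of the approximation is measured by $1-k^4V$, which is again a low-degree polynomial. It therefore stays small under any law that has a moderate low-degree likelihood ratio. This handles smoothed signs.

For an arbitrary function of $p$ we integrate by parts transversally to the level sets of $p$, which produces only quotients of the same kind. Finally, a cavity argument centers the model (1) at the AMP fixed point.

Several ingredients are borrowed:

- The comparison of a polynomial with its derivatives is due to Kane [19].
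- The use of a conformal map to approximate the heat semigroup in $L^r$ follows [21, 22].
- The integration by parts is that of Malliavin calculus [23].
- The sequential exposure of the matrix is Bolthausen's [24], in the orthogonalized form of [25].

## 2 Phase transition for polynomial statistics

For $t\ge0$ let $f_t(y)=\mathbb E[X_1\mid tX_1+\sqrt t\,z=y]$ with $z\sim\mathcal N(0,1)$. Define the *state evolution map*

$$\Phi_n(t)=\lambda_n\,\mathbb E\big[f_t(tX_1+\sqrt t\,z)^2\big].$$

In the variable $t=\lambda_n\tau$, the state evolution of [1] is the iteration of $\Phi_n$. Hence a point $h$ with $\Phi_n(h)<h$ is a barrier for AMP. Our main result says that it is a barrier for every low-degree statistic.

For $x\in[-b,b]^2$, let $W_x$ denote the matrix (1) with $(X_1,X_2)$ set equal to $x$.

**Theorem 1 (Polynomial statistics see only the scalar channel).** *There is an absolute constant $c_0>0$ with the following property. Fix $h>0$ with $\limsup_n\Phi_n(h)<h$, and assume $\sigma_n^{c_0}\ge\ln n$. For large $n$ there is a randomized map from $\mathbb R^2$ to symmetric matrices whose output $\widetilde W_x$, on the input $\sqrt h\,x+z$ with $z\sim\mathcal N(0,I_2)$, satisfies*

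$$d_{\rm TV}\big(p(W_x),\,p(\widetilde W_x)\big)\le\sigma_n^{-c_0}$$

*for all $x\in[-b,b]^2$ and all $(s,d)$-statistics $p$ with $s,d\le\sigma_n^{c_0}$.*

Thus any decision about $(X_1,X_2)$ made from $p(W)$ can be imitated by an observer of two scalar gaussian channels. If $\rho_n=n^{-\beta}$ with $\beta\in[0,1/2)$, then $s$ and $d$ may be as large as $n^{c_0(1/2-\beta)}$.

To state the consequence for the mean-square error, set

$${\rm MMSE}_{s,d}=\inf_p\ \mathbb E\big(X_1X_2-\mathbb E[X_1X_2\mid p(W)]\big)^2,$$

where the infimum runs over $(s,d)$-statistics. By exchangeability, this bounds from below the error per off-diagonal entry of any matrix estimator in which each entry is a measurable function of its own $(s,d)$-statistic.

**Corollary 1 (Mean-square error of polynomial statistics).** *Assume $\sigma_n^{c_0}\ge\ln n$ and $s,d\le\sigma_n^{c_0}$.*

*(a) Let $\rho_n\to0$, and let $\xi,\xi'$ be independent with law $p_X$. Then $\rho_n^{-2}\,{\rm MMSE}_{s,d}\to1$ whenever*

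$$w<w_c:=\sup_{h>0}\frac{h}{\mathbb E[\xi\xi'e^{h\xi\xi'}]}.$$

*One has $w_c=1/e$ for the Bernoulli prior and $w_c=1$ for the Bernoulli-Rademacher prior.*

*(b) Let $\rho_n=\rho$ be fixed, so that $\lambda$ and $\Phi$ do not depend on $n$. Put $h_*=\inf\{h>0:\Phi(h)<h\}$. Then*

$$\liminf_n{\rm MMSE}_{s,d}\ge\rho^2-(h_*/\lambda)^2 .$$

Theorem 1 is proved in appendix B from a more general result stated in appendix A. The corollary is proved in appendix G.

**Remark 1: Sharpness.** The other side of each transition is known. For the Bernoulli prior with $w>1/e$, message passing recovers almost all of the support [5]. Polynomials of logarithmic degree also achieve vanishing normalized error there, under mild conditions on $\rho_n$ [12]. For $w>1$ the top eigenvector $v$ of $W$ is correlated with $X$ [26], and $v_1v_2$ is approximated by the ratio $(W^\ell)_{12}/\operatorname{tr}W^\ell$ with even $\ell=O(\ln n)$. The bound in (b) equals the error of Bayes AMP whenever its fixed point is strictly stable, see [11].

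**Remark 2: What is not proved.** Our exponent $c_0$ is small, and we have not optimized it. For polynomials without post-processing, [11, 12] reach higher degrees. Theorem 1 is also not a lower bound against all polynomial-time algorithms.

## 3 Detection by polynomial threshold tests

Let $Q=\mathcal N(0,I_N)$, and let $P$ be any law on $\mathbb R^N$ with finite moments up to order $D$. Its *degree-$D$ likelihood ratio* is the unique polynomial $L$ of degree at most $D$ such that $\mathbb E_Pg=\mathbb E_Q[Lg]$ for all polynomials $g$ of degree at most $D$. The low-degree method consists in bounding

$$\Gamma_D(P)=\|L\|_{L^2(Q)}\ge1 .$$

An *$(s,d)$-threshold test* is a $\{0,1\}$-valued function of the $s$ bits $\mathbb I(p_j>0)$, where $p$ is an $(s,d)$-statistic.

**Theorem 2 (Low-degree bounds control threshold tests).** *There is an absolute constant $C_0$ with the following property. Let $\epsilon\in(0,1)$, $\Gamma=\Gamma_D(P)$ and $D\ge(2sd\,\Gamma/\epsilon)^{C_0}$. Then every $(s,d)$-threshold test $f$ satisfies*

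$$\big|\mathbb E_Pf-\mathbb E_Q[Lf]\big|\le\epsilon .$$

*Consequently,*

$$\mathbb E_Pf\le\Gamma\sqrt{\mathbb E_Qf}+\epsilon,\qquad |\mathbb E_Pf-\mathbb E_Qf|\le\tfrac12\sqrt{\Gamma^2-1}+\epsilon .$$

The dimension $N$ plays no role. For $s,d$ up to a small power of $D\to\infty$, bounded $\Gamma$ rules out strong detection and $\Gamma\to1$ rules out weak detection. The case $\Gamma=1$ reads as follows.

**Corollary 2 (Bounded independence fools threshold functions).** *Suppose the moments of $P$ agree with those of $Q$ up to degree $\lceil(2d/\epsilon)^{C_0}\rceil$. Then $|P(p>0)-Q(p>0)|\le\epsilon$ for every polynomial $p$ of degree at most $d$.*

For the spiked model we obtain the following.

**Corollary 3 (Detection of a centered spike).** *Let $p_X$ have mean zero, let $w<1$, and let $\sigma_n\to\infty$. Consider $(s,d)$-threshold tests with $s,d\le\sigma_n^{c_0}$. If they accept the noise $Z$ with probability $o(1)$, then they accept $W$ with probability $o(1)$.*

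## Broader impact

This work is theoretical. Low-degree calculations are widely used to predict which inference tasks are out of reach, and our results enlarge the class of procedures for which those predictions are theorems.

## Appendix A: General results on polynomial statistics

We write $|\cdot|$ for the Euclidean (Hilbert–Schmidt) norm of a tensor and $\|\cdot\|_r$ for the norm of $L^r(Q)$. We put $\exp_D(u)=\sum_{j\le D}u^j/j!$. The constants $C,c$ may change from line to line. They are absolute except in appendices B and G.

Theorem 1 is an application of the following statement. It says that a random shift with small self-overlap is invisible to polynomial statistics.

**Theorem 3 (Invisible shifts).** *There is an absolute constant $C_0$ with the following property. Let $q,s,d\ge1$ be integers, let $\epsilon\in(0,1)$, and let $D\ge(2qsd/\epsilon)^{C_0}$. Let $(R,S)$ be a pair of random vectors in $\mathbb R^N$ with $|R|,|S|\le e^q$, independent of $Z\sim Q$. Put $\theta_t=R+tS$, and denote an independent copy by a prime. Suppose that for all $t\in[0,1]$,*

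$$\mathbb E\Big[\big(1+(D\langle S,S'\rangle)^{2q}\big)\exp_D\big(|\langle\theta_t,\theta_t'\rangle|\big)\Big]\le e^q. \tag{2}$$

*Then $d_{\rm TV}\big(p(R+Z),\,p(R+S+Z)\big)\le\epsilon$ for every $(s,d)$-statistic $p$.*

We use three standard facts. The first two concern a nonzero polynomial $g$ of degree at most $d$. They are hypercontractivity [23] and the Carbery–Wright inequality [27]:

$$\|g\|_r\le(Cr)^d\|g\|_1\quad(r\ge2),\qquad Q\big(|g|\le u\|g\|_2\big)\le Cd\,u^{1/d}. \tag{3}$$

The third concerns a smooth function $\phi$ with Hermite components $\phi_l$ of degree $l$:

$$\|\nabla^j\phi\|_2^2=\sum_l l(l-1)\cdots(l-j+1)\,\|\phi_l\|_2^2. \tag{4}$$

**Definition.** An *$A$-weight* is a polynomial $V\ge1$ such that

$$\deg V\le A,\qquad \mathbb E_QV\le e^A,\qquad |\nabla^jV|\le A^jV\ \text{ everywhere, for all } j\ge1 .$$

A *quotient of complexity $A$* is a function $U=G/\sqrt V$ with $|U|\le1$ everywhere, where $V$ is an $A$-weight and $G$ is a tensor-valued polynomial.

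By Leibniz's rule, Hölder's inequality and (3), a product of $k$ $A$-weights is a $Ck^2A$-weight. Hence tensor products and matrix products of $k$ quotients of complexity $A$ are quotients of complexity $Ck^2A$.

The next two propositions are proved in appendices E and F.

**Proposition 1 (Normalization).** *Let $G\not\equiv0$ be a tensor-valued polynomial of degree at most $d$, where $d\ge1$. Let $\gamma\in(0,1/2)$ and $q\ge1$. There is a smooth function $\omega>0$ such that $U=\omega G$ has the following properties.*

*(i) Both $U$ and $\frac12\gamma^2\nabla U$ are quotients of complexity $(2qd/\gamma)^C$.*

*(ii) $\mathbb E\big[1-|U(a+Z)|^2\big]\le Cd^3\gamma$ for every $a$ with $|a|\le2e^q$.*

**Proposition 2 (Division).** *Let $U$ be a quotient of complexity $A\ge2$, and let $D\ge A^C$. There is a polynomial $H$ of degree at most $D$ such that*

$$\|U-H\|_{L^2(P)}\le e^{-A}$$

*for every law $P$ with $\Gamma_D(P)\le e^A$. This includes $P=Q$.*

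## Appendix B: Cavity analysis and proof of theorem 1

We drop the index $n$ and put $\mu=\sqrt{\lambda/n}=\sqrt w/\sigma$. Fix $\delta\in(0,1/2)$ such that $\Phi(h)\le(1-2\delta)h$ for large $n$. Constants may depend on $b,w,h,\delta$. We take $c_0=1/(20C_0)$, where $C_0\ge1$ is valid in theorems 2 and 3. In particular $\sigma\ge\ln^{20}n$.

In this appendix $X$ denotes $(X_3,\dots,X_n)$, and $W'$ denotes the corresponding minor of $W$.

### B.1 An overlap bound

**Lemma 1.** *Fix $a,v>0$ with $av<1$. Let $O$ be a sum of independent centered variables, each bounded by $\beta$, with $\operatorname{Var}O\le v$. If $\beta^2(D+k)\le c(a,v)$, then*

$$\mathbb E\big[O^{2k}\exp_D(aO^2/2)\big]\le C(a,v)^{k+1}\,k!\,.$$

*Proof.* Choose $\nu\in(v,1/a)$. From $e^y\le1+y+y^2e^{|y|}/2$ we get $\mathbb Ee^{uO}\le e^{\nu u^2/2}$ whenever $\beta|u|$ is small enough.

For $1\le j\le D+k$, use the inequality $y^{2j}\le(2j/eu)^{2j}(e^{uy}+e^{-uy})$ with $u^2=2j/\nu$. It gives

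$$\mathbb EO^{2j}\le2(2\nu j/e)^j\le2(2\nu)^jj!\,.$$

The expectation in the lemma is therefore at most

$$2(2\nu)^kk!\sum_{j\ge0}\binom{j+k}{k}(a\nu)^j=2(2\nu)^kk!\,(1-a\nu)^{-k-1}.\qquad\square$$

### B.2 A stable fixed point

By [28], $\Phi$ is differentiable for $t>0$, with

$$\Phi'(t)=\lambda\,\mathbb E\big[\operatorname{Var}(X_1\mid tX_1+\sqrt t\,z)^2\big]\ge0 .$$

Let $\hat h$ maximize $(1-\delta)t-\Phi(t)$ over $[0,h]$. The maximum is at least $\delta h$, so $\hat h>0$. For $t\le\hat h$ we then have

$$\hat h-\Phi(\hat h)\ge\delta h,\qquad 0\le\Phi(\hat h)-\Phi(t)\le(1-\delta)(\hat h-t),\qquad\Phi'(\hat h)\le1-\delta. \tag{5}$$

Set

$$\eta=\mu\ln^2n=o(1),\qquad H_0=\hat h-\Phi(\hat h)-\eta>0,\qquad K=\lceil\delta^{-1}\ln n\rceil .$$

### B.3 Sequential exposure of the minor

Below, the vectors $z_k$ and the scalars $\zeta_k$ are fresh standard gaussians. Start from the side information $y_0=H_0X+\sqrt{H_0}\,z_0$. For $k=1,\dots,K$ do the following.

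1. By a fixed measurable rule, choose a unit vector $u_k$ orthogonal to $u_1,\dots,u_{k-1}$ such that $f_{H_{k-1}}(y_{k-1})\in\operatorname{span}(u_1,\dots,u_k)$. Here $f_t$ acts entrywise.
2. Put $a_k=\mu\langle u_k,X\rangle$, and let $\alpha_k$ be a nearest nonzero multiple of $n^{-4}$.
3. Put $r_k=a_kX+z_k$ and $g_k=a_k^2/\mu+\sqrt2\,\zeta_k$.
4. Put $y_k=y_{k-1}+\alpha_kr_k$ and $H_k=H_{k-1}+\alpha_k^2$.

We also define $u_{K+1}$ by step 1. Let $\Pi_k$ be the projector onto $\{u_1,\dots,u_k\}^\perp$, and write $\Pi=\Pi_K$. With a fresh noise matrix $Z'$, set

$$W'=\sum_{k=1}^K\Big(g_ku_ku_k^\top+u_k(\Pi_kr_k)^\top+(\Pi_kr_k)u_k^\top\Big)+\Pi(\mu XX^\top+Z')\Pi. \tag{6}$$

The pair $(X,W')$ has the law prescribed by (1). To see this, condition on $X$ and on the first $k-1$ rounds. By orthogonal invariance and backward induction on $k$, the terms of index at least $k$, together with the last term, have the law of $\Pi_{k-1}(\mu XX^\top+Z')\Pi_{k-1}$.

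Now replace $a_k$ by $\alpha_k$ in step 3. This moves the conditional mean of $(r_k,g_k)$ by $O(n^{-3})$. The law of the whole process therefore changes by at most $1/n$ in total variation. From here on we use the modified process.

The modified process can be built from the single path $y(t)=tX+B(t)$, where $B$ is a standard Brownian motion in $\mathbb R^{n-2}$. We take $y_k=y(H_k)$. Indeed $H_k$ is determined by $X$ and the path up to time $H_{k-1}$, so $(B(H_k)-B(H_{k-1}))/\alpha_k$ is a fresh standard gaussian vector.

Given the path up to a fixed time $t$, the entries of $X$ are independent, with mean vector $m(t)=f_t(y(t))$. Write $m=m(\hat h)$, and let $v_i$ be the conditional variances at time $\hat h$.

### B.4 Convergence to the fixed point

Let $\mathcal T$ consist of $\hat h$ and the points of $H_0+n^{-8}\mathbb Z_{\ge0}$ that lie in $[0,\hat h]$. A *candidate* is a deterministic sequence $(\alpha_1,\dots,\alpha_k)$ of nonzero multiples of $n^{-4}$, with $0\le k\le K$ and $H_k\le\hat h$. There are $e^{O(\ln^2n)}$ candidates. For each one, step 1 defines $u_1,\dots,u_{k+1}$ as functions of the path up to time $H_k$.

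Let $\mathcal E$ be the event that the following two statements hold.

- **(E1)** For all $t\in\mathcal T$, $\big|\mu^2|m(t)|^2-\Phi(t)\big|\le\eta/2$. Moreover $\mu^2\sum_iv_i^2\le1-\delta/2$.
- **(E2)** For all $t\in\mathcal T$ and all candidates with $H_k\le t$, the projection of $X-m(t)$ onto $\operatorname{span}(u_1,\dots,u_{k+1},m(t))$ has norm at most $C\ln^{3/2}n$.

We claim that $\mathbb P(\mathcal E)\ge1-1/n$. The sums in (E1) have i.i.d. nonnegative terms of size $O(\mu^2)$. Their means are $\frac{n-2}n\Phi(t)$ and $\frac{n-2}n\Phi'(\hat h)$. By Bernstein's inequality and (5), each condition fails with probability at most $2e^{-c\ln^4n}$.

The subspace in (E2) is determined by the path up to time $t$ and has dimension at most $K+2$. By Hoeffding's inequality, each coordinate of $X-m(t)$ in an orthonormal basis of it exceeds $C\ln n$ in absolute value with probability at most $2e^{-cC^2\ln^2n}$. For large $C$, a union bound proves the claim.

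Now work on $\mathcal E$, and suppose that $H_k\le\hat h$ for some $k<K$. Since $m(H_k)\in\operatorname{span}(u_1,\dots,u_{k+1})$,

$$\sum_{j\le k+1}a_j^2=\mu^2\big|m(H_k)+(I-\Pi_{k+1})(X-m(H_k))\big|^2 .$$

Thus (E1) and (E2) give $|H_{k+1}-H_0-\Phi(H_k)|\le\eta$. By (5) and the choice of $H_0$,

$$0\le\hat h-H_{k+1}\le(1-\delta)(\hat h-H_k)+2\eta .$$

By induction, the true sequence $\alpha=(\alpha_1,\dots,\alpha_K)$ is a candidate, and $\hat h-H_K=O(\eta)$.

It follows that $\mu^2|(I-\Pi)X|^2=\Phi(\hat h)+O(\eta)$. By (E2) at $t=\hat h$, the same holds with $m$ in place of $X$. Comparing with (E1), we obtain on $\mathcal E$

$$\mu^2|\Pi m|^2=O(\eta),\qquad\mu^2|m|^2\le h. \tag{7}$$

So the part of the signal that remains in the last term of (6) is almost centered.

### B.5 The conditional model

Let $\mathcal G$ be generated by the path up to time $\hat h$ and by $\zeta_1,\dots,\zeta_K$. Let $\pi$ be the law of $X$ given $\mathcal G$, which is a product measure.

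Define a label $\Lambda$ equal to $\alpha$ on $\mathcal E$ and to $*$ otherwise. It takes at most $M=e^{O(\ln^2n)}$ values. Let $\mathcal F$ be generated by $\mathcal G$ and $\Lambda$.

With probability at least $1-2/n$, the observed label differs from $*$ and has conditional probability at least $1/(nM)$ given $\mathcal G$. We condition on such an outcome of $\mathcal F$. Then:

- the law of $X$ is bounded by $nM\pi$, and $\mathcal E$ holds almost surely;
- $\Pi$, $m$ and the sum over $k$ in (6) are fixed.

Replacing the upper left $2\times2$ block of $W_x$ by pure noise costs $O(\mu)$ in total variation. The rest of row $i\in\{1,2\}$ equals $\mu x_im+\mu x_i\bar X$ plus standard noise, where $\bar X=X-m$.

Equip the symmetric matrices on the range of $\Pi$ with the inner product $\frac12\operatorname{tr}(AB)$. This makes $\Pi Z'\Pi$ a standard gaussian vector. The full matrix is then a fixed affine function of $R+S$ plus an independent standard gaussian vector, where

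$$R=\big(\mu\,\Pi XX^\top\Pi,\;0,\;0\big),\qquad S=\big(0,\;\mu\,x\otimes\bar X,\;0\big).$$

The three components correspond to the minor, the two rows and the $2\times2$ block. Composition with an affine map preserves the class of $(s,d)$-statistics.

We check (2) with $q=\lceil\ln^5n\rceil$ and $D=\lfloor\sqrt\sigma\rfloor$. Clearly $|R|,|S|\le e^q$. For two independent copies of $X$, put $O=\mu\langle\bar X,\bar X'\rangle$. Then $|\langle S,S'\rangle|\le2b^2\mu|O|$. Also

$$\mu\langle\Pi X,\Pi X'\rangle=O-\mu\langle(I-\Pi)\bar X,(I-\Pi)\bar X'\rangle+\mu\langle\Pi m,\bar X+\bar X'\rangle+\mu|\Pi m|^2 .$$

By (E2) and (7), the last three terms are bounded by $C\ln^2n$. Since $\langle R,R'\rangle=\frac12\mu^2\langle\Pi X,\Pi X'\rangle^2$, we get

$$|\langle\theta_t,\theta_t'\rangle|\le(1+\delta/2)\,O^2/2+C\ln^4n .$$

Under $\pi\otimes\pi$, the variable $O$ is a sum of independent centered terms bounded by $4b^2\mu$. Its variance is $\mu^2\sum_iv_i^2\le1-\delta/2$. So lemma 1 applies with $a=1+\delta/2$ and $k\in\{0,q\}$.

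For $u,u'\ge0$ we have $\exp_D(u+u')\le e^{u'}\exp_D(u)$. Hence the left side of (2) is at most

$$C\,(nM)^2\,e^{C\ln^4n}\,\big(1+(CD^2\mu^2q)^q\big).$$

Since $D^2\mu^2q\to0$, this is at most $e^q$ for large $n$.

Take $\epsilon=\sigma^{-c_0}/2$. Then $(2qsd/\epsilon)^{C_0}\le(8\sigma^{8c_0})^{C_0}\le D$. By theorem 3, deleting $S$ changes the conditional law of the statistic by at most $\epsilon$.

### B.6 The simulation

After this deletion, the matrix consists of the minor $W'$, a pure noise $2\times2$ block, and two rows with laws $\mathcal N(\mu x_im,I)$. The law of $(W',m)$ does not depend on $x$.

The randomized map is defined as follows. It samples $(W',m)$ and the noise block. It puts $e=\mu m/\sqrt h$ if $\mu^2|m|^2\le h$, and $e=0$ otherwise. On input $(\tilde y_1,\tilde y_2)$ it fills row $i$ with

$$\tilde y_i\,e+(I-ee^\top)^{1/2}z^{(i)},$$

where $z^{(i)}$ is a fresh standard gaussian vector.

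If $\tilde y_i\sim\mathcal N(\sqrt h\,x_i,1)$, then by (7) this row has law $\mathcal N(\mu x_im,I)$ on $\mathcal E$. Averaging over $\mathcal F$, the total error is $\epsilon+O(\mu)+O(1/n)\le\sigma^{-c_0}$. This proves theorem 1. $\square$

## Appendix C: Proof of theorem 3 by interpolation

Put $Y_t=\theta_t+Z$. For a small absolute constant $c$, set

$$\gamma=c\,\epsilon/(sd)^3,\qquad\kappa=c\,\epsilon^2\gamma^4/s .$$

For large $C_0$ we have $\kappa\ge1/D$.

### C.1 Quotients do not align with the shift

**Lemma 2.** *Let $T$ be a matrix-valued quotient with $N$ columns, of complexity $(2qsd/\epsilon)^C$. If $C_0$ is large enough, then $\mathbb E|T(Y_t)S|^2\le5\kappa$ for all $t\in[0,1]$.*

*Proof.* Let $L_\theta$ be the degree-$D$ likelihood ratio of $\mathcal N(\theta,I)$. Its Hermite coefficients are $\theta^\alpha/\sqrt{\alpha!}$. Therefore, as in [7],

$$\mathbb E_Q[L_\theta L_{\theta'}]=\exp_D\langle\theta,\theta'\rangle .$$

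By (2), the law $P_t$ of $Y_t$ satisfies $\Gamma_D(P_t)^2\le e^q$.

The function $(T^\top T)^{\otimes q}$ is a quotient of complexity $A=(2qsd/\epsilon)^{C'}$. We may assume $A\ge2q^2+q\ln(1/\kappa)$. Let $H$ be its approximation from proposition 2, so that $\|H\|_2\le2$. Then

$$\mathbb E|T(Y_t)S|^{2q}=\mathbb E\big\langle(T^\top T)^{\otimes q}(Y_t),S^{\otimes2q}\big\rangle\le\mathbb E\big\langle H(Y_t),S^{\otimes2q}\big\rangle+e^{2q^2-A}.$$

The last term is at most $\kappa^q$.

Since $\deg H\le D$, the first term equals $\mathbb E_Q\langle H,\mathbb E_{R,S}[S^{\otimes2q}L_{\theta_t}]\rangle$. By the Cauchy–Schwarz inequality and (2), it is at most

$$2\,\Big(\mathbb E\big[\langle S,S'\rangle^{2q}\exp_D\langle\theta_t,\theta_t'\rangle\big]\Big)^{1/2}\le2e^{q/2}\kappa^q .$$

So $\mathbb E|T(Y_t)S|^{2q}\le3e^{q/2}\kappa^q$. Jensen's inequality finishes the proof. $\square$

### C.2 Integration by parts across the level sets

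Let $r\le s$ be the maximal rank of the Jacobian of $p$. If $r=0$ then $p$ is constant and there is nothing to prove. Otherwise choose $r$ components of $p$ whose Jacobian $J$, an $r\times N$ matrix, satisfies $g:=\det(JJ^\top)\not\equiv0$. Put

$$G=J^\top\operatorname{adj}(JJ^\top)\,J .$$

This is a symmetric matrix polynomial of degree at most $2sd$. On the dense set $\{g>0\}$, it equals $g$ times the projector onto the span of all the gradients $\nabla p_j$.

Let $U=\omega G$ be given by proposition 1, and put $\chi=|U|\in[0,1]$. The identities

$$\chi=\operatorname{tr}U/\sqrt r,\qquad\chi\,\nabla p_j=\sqrt r\,U\nabla p_j\quad(1\le j\le s) \tag{8}$$

hold on $\{g>0\}$, and hence everywhere by continuity.

The first identity shows that $\chi$ is smooth and that $\nabla\chi$ is a fixed linear image of $\nabla U$. Since $\chi=|U|$, we also have $|\nabla\chi|\le|\nabla U|$. Thus $\frac12\gamma^2\nabla\chi$ is a quotient as well.

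Let $F:\mathbb R^s\to[0,1]$ be smooth with bounded gradient, and put $f=F\circ p$. By (8), $\chi\langle\nabla f,S\rangle=\sqrt r\,\langle\nabla f,US\rangle$. Gaussian integration by parts in $Z$, conditionally on $(R,S)$, gives

$$\frac{d}{dt}\mathbb E[(f\chi)(Y_t)]=\mathbb E\Big[f\cdot\Big(\sqrt r\,\big(\langle US,Z\rangle-\operatorname{div}(US)\big)+\langle\nabla\chi,S\rangle\Big)\Big],$$

with all functions evaluated at $Y_t$. No derivative of $F$ remains.

For a bounded smooth vector field $v$ with bounded derivative, one has [23]

$$\mathbb E\big(\langle v,Z\rangle-\operatorname{div}v\big)^2\le\mathbb E|v|^2+\mathbb E|\nabla v|^2 .$$

Use this with $v=US$. Then apply lemma 2 to $U$, $\frac12\gamma^2\nabla U$ and $\frac12\gamma^2\nabla\chi$, each viewed as a linear map acting on $S$. We obtain

$$\Big|\frac{d}{dt}\mathbb E[(f\chi)(Y_t)]\Big|\le C\sqrt{s\kappa}\,\gamma^{-2}.$$

By proposition 1(ii), applied conditionally on $\theta_t$, we have $\mathbb E[1-\chi(Y_t)]\le C(sd)^3\gamma$. Therefore

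$$|\mathbb Ef(Y_1)-\mathbb Ef(Y_0)|\le C\sqrt{s\kappa}\,\gamma^{-2}+C(sd)^3\gamma\le\epsilon .$$

The supremum of the left side over such $F$ is the total variation distance. $\square$

## Appendix D: Proof of theorem 2

We may assume that no $p_j$ vanishes identically. Put $\gamma=c\,\epsilon^2/(s^2d^3\Gamma^2)$. Let $U_j=\omega_jp_j$ be given by proposition 1 with $q=1$.

The functions $U_j^2$ and $\prod_{j\in I}U_j$, for $I\subseteq\{1,\dots,s\}$, are quotients of complexity $A=(2sd\,\Gamma/\epsilon)^C$. Let $U$ be any of them, and let $H$ be given by proposition 2. Since $\mathbb E_PH=\mathbb E_Q[LH]$,

$$\big|\mathbb E_PU-\mathbb E_Q[LU]\big|\le2\Gamma e^{-A}. \tag{9}$$

Write $f=F(\varsigma_1,\dots,\varsigma_s)$, where $\varsigma_j=2\,\mathbb I(p_j>0)-1$ and $F:[-1,1]^s\to[0,1]$ is multilinear. The coefficients of $F$ are bounded by $1$, and $F$ is $1$-Lipschitz in each variable. Put $\tilde f=F(U_1,\dots,U_s)$. Since $|\varsigma_j-U_j|=1-|U_j|$,

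$$|f-\tilde f|\le\sum_j(1-U_j^2).$$

Proposition 1(ii) and the Cauchy–Schwarz inequality give

$$\mathbb E_Q\big[|L|(1-U_j^2)\big]\le\Gamma\sqrt{Cd^3\gamma}.$$

By (9), $\mathbb E_P[1-U_j^2]$ obeys the same bound up to $2\Gamma e^{-A}$. Applying (9) also to the $2^s$ monomials of $\tilde f$, we find

$$\big|\mathbb E_Pf-\mathbb E_Q[Lf]\big|\le2s\Gamma\sqrt{Cd^3\gamma}+2(s+2^s)\Gamma e^{-A}\le\epsilon .$$

The two consequences follow from the Cauchy–Schwarz inequality, applied to $\mathbb E_Q[Lf]$ and to $\mathbb E_Q[(L-1)(f-\frac12)]$. $\square$

## Appendix E: Proof of proposition 1

The next lemma is a vector form of an estimate of Kane [19]. We include a proof.

**Lemma 3.** *If $g$ is a tensor-valued polynomial of degree at most $d$, then $Q\big(|\nabla g|>|g|/\gamma\big)\le Cd^2\gamma$.*

*Proof.* A nonzero trigonometric polynomial $\phi$ of degree at most $d$ satisfies

$$|\phi'(t)/\phi(t)|\le d+\sum_j|e^{it}-\tau_j|^{-1}$$

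for at most $2d$ complex numbers $\tau_j$. For $u\ge2d$, the inequality $|\phi'(t)|>u|\phi(t)|$ thus forces $e^{it}$ to lie within $4d/u$ of some $\tau_j$. So it holds on at most a fraction $Cd^2/u$ of the circle. This bound is trivial if $u<2d$ or if $\phi\equiv0$.

Apply it to $\phi(t)=\langle\xi,g(Z\cos t+Z'\sin t)\rangle$, where $\xi,Z,Z'$ are independent standard gaussians. This process is stationary, so

$$\mathbb P\big(|\phi'(0)|>u|\phi(0)|\big)\le Cd^2/u .$$

Now condition on $Z$. The bilinear form $\phi'(0)$ has second moment $|\nabla g(Z)|^2$ and fourth moment at most $9|\nabla g(Z)|^4$. By the Paley–Zygmund inequality, $|\phi'(0)|\ge|\nabla g(Z)|/2$ with probability at least $1/16$. Also $|\phi(0)|>6|g(Z)|$ with probability at most $1/36$.

Hence, if $|\nabla g(Z)|>|g(Z)|/\gamma$, then $|\phi'(0)|>|\phi(0)|/(12\gamma)$ with conditional probability at least $1/32$. Taking $u=1/(12\gamma)$ proves the lemma. $\square$

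We turn to the proposition. Taylor's formula and (4) give

$$\|G\|_2\le e\,(1+|a|\sqrt d)^d\,\|G(a+\cdot)\|_2 .$$

Rescale $G$ by a positive constant so that $\|G\|_2=e(1+2e^q\sqrt d)^d\gamma^{-d-1}$. Then $\|G(a+\cdot)\|_2\ge\gamma^{-d-1}$ whenever $|a|\le2e^q$. Define

$$\mathbf g=(\gamma^{2j}\nabla^jG)_{j\ge0},\qquad V=1+|\mathbf g|^2,\qquad U=G/\sqrt V .$$

*Proof of (i).* We have $|\nabla^j\mathbf g|\le\gamma^{-2j}|\mathbf g|$. Leibniz's rule then gives $|\nabla^jV|\le(2\gamma^{-2})^jV$. By (4), $\mathbb E_QV\le1+(d+1)d^d\|G\|_2^2$. So $V$ is a $(2qd/\gamma)^C$-weight, and $U$ is a quotient. Moreover

$$\nabla U=\frac{V\nabla G-\frac12G\otimes\nabla V}{\sqrt{V^3}},\qquad|\nabla U|\le2\gamma^{-2}.$$

Hence $\frac12\gamma^2\nabla U$ is a quotient with weight $V^3$.

*Proof of (ii).* Apply the Carbery–Wright inequality (3) to $|G(a+\cdot)|^2$. Apply lemma 3 to $\nabla^jG(a+\cdot)$ for each $j<d$. Outside an event of probability $Cd^3\gamma$, at the point $a+Z$ we have

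$$|G|\ge1/\gamma\qquad\text{and}\qquad|\nabla^jG|\le\gamma^{-j}|G|\ \text{ for all } j .$$

There $V\le\big(\gamma^2+(1-\gamma^2)^{-1}\big)|G|^2$, and so $1-|U|^2\le3\gamma^2$. $\square$

## Appendix F: Proof of proposition 2

We need polynomial approximation in a norm stronger than $L^2(Q)$, where plain truncation of the Hermite series is not adequate. Let $\mathsf T_t\phi=\sum_le^{-tl}\phi_l$ be the Ornstein–Uhlenbeck semigroup.

**Lemma 4.** *Let $|\phi|\le1$ and $\eta\in(0,1]$. For each $m$ there is a polynomial $k$ of degree at most $m$ with*

$$\|\mathsf T_{2\eta}\phi-k\|_{32}\le(3/\eta)^{17}\exp\big(-m(\eta/3)^{16}\big).$$

*Proof.* Put $M(y)=1+\sum_le^{-\eta l}|\phi_l(y)|$. Then $\|M\|_2\le3/\eta$. For almost every $y$, the function

$$F_y(\zeta)=\sum_l(e^{-\eta}\zeta)^l\phi_l(y)$$

is holomorphic in the unit disc, continuous on its closure, and bounded by $M(y)$. By Mehler's formula it is bounded by $1$ on $[-1,1]$.

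The map $\tanh$ sends the strip $|\operatorname{Im}z|<\pi/4$ conformally onto the disc. The three-lines theorem, applied to each half of the strip, gives

$$|F_y(\tanh z)|\le M(y)^{4|\operatorname{Im}z|/\pi}.$$

Therefore the function

$$u\mapsto F_y\big(\tanh(\tfrac1{16}\operatorname{artanh}u)\big)=\sum_{j\ge0}g_j(y)\,u^j$$

is bounded by $M(y)^{1/16}$ in the unit disc. By Cauchy's estimate, $|g_j|\le M^{1/16}$.

The inner map vanishes at $0$ and has real Taylor coefficients. So $g_j$ is a fixed real linear combination of $\phi_0,\dots,\phi_j$. In particular it is a polynomial of degree at most $j$.

At $u_0=\tanh(16\operatorname{artanh}e^{-\eta})$ the series equals $\mathsf T_{2\eta}\phi(y)$. Moreover

$$1-u_0\ge\tanh(\eta/2)^{16}\ge(\eta/3)^{16}.$$

Take $k=\sum_{j\le m}g_ju_0^j$. The pointwise error is at most $M^{1/16}u_0^m/(1-u_0)$, and $\|M^{1/16}\|_{32}=\|M\|_2^{1/16}\le3/\eta$. $\square$

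**Lemma 5.** *Let $V$ be an $A$-weight with $A\ge2$, and let $J\ge1$ be an integer. There is a polynomial $k$ of degree at most $C(AJ)^{33}$ with $\|V^{-1/4}-k\|_{32}\le e^{-J}$.*

*Proof.* Put $f=V^{-1/4}\in(0,1]$. We first bound the derivatives of $f$. Fix $y$ and define

$$[\psi]=\sum_{j\ge0}\frac{|\nabla^j\psi(y)|}{(3A)^j\,j!}.$$

By Leibniz's rule this seminorm is submultiplicative. For $\psi=V/V(y)-1$ we have $[\psi]\le e^{1/3}-1\le\frac12$. The binomial series of $(1+\psi)^{-1/4}$ has coefficients bounded by $1$, so $[f]\le2$. Thus, everywhere,

$$|\nabla^jf|\le2\,j!\,(3A)^j .$$

Next, for every integer $l\ge0$,

$$l^{2J}\le(4J)^{2J}+4^J\,l(l-1)\cdots(l-2J+1).$$

Combining this with (4) and $1-e^{-2\eta l}\le2\eta l$, we get

$$\|(I-\mathsf T_{2\eta})^Jf\|_2\le(2\eta)^J\Big((4J)^J+2^{J+1}(6AJ)^{2J}\Big)\le(300\,\eta A^2J^2)^J .$$

The same function is bounded pointwise by $2^J$. Its $L^{32}$ norm is therefore at most $2^J(300\,\eta A^2J^2)^{J/16}$. For $\eta=c/(AJ)^2$ this is at most $e^{-J}/2$.

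Finally, $f-(I-\mathsf T_{2\eta})^Jf=\mathsf T_{2\eta}\phi$ for some $\phi$ with $|\phi|\le2^J$. Lemma 4 with $m=C(AJ)^{33}$ approximates this term within $e^{-J}/2$. $\square$

We can now prove the proposition. Write $U=G/\sqrt V$. Since $|G|^2\le V$, we have $\deg G\le A$. Take $k$ from lemma 5 with $J=\lceil C_1A\rceil$, where $C_1$ is a large absolute constant. Put

$$H=k^2G,\qquad E=1-k^4V .$$

At every point of $\mathbb R^N$,

$$|U-H|=|U|\,\big|1-k^2\sqrt V\big|\le|E|. \tag{10}$$

We have $\|V^{-1/4}\|_{32}\le1$ and $\|k\|_{32}\le2$. Hölder's inequality gives $\|V^{-1}-k^4\|_8\le15e^{-J}$. By (3), $\|V\|_8\le e^{CA}$. Hence

$$\|E\|_4\le15\,e^{CA-J}.$$

Both $H$ and $E^2$ are polynomials of degree at most $CA^{66}\le D$. Therefore, for every $P$ with $\Gamma_D(P)\le e^A$,

$$\mathbb E_PE^2\le e^A\|E^2\|_2=e^A\|E\|_4^2\le e^{-2A},$$

provided $C_1$ is large enough. Together with (10), this proves the proposition. $\square$

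## Appendix G: Proof of corollaries 1 and 3

*Corollary 1(a).* For $j\in\{0,1\}$ put $\ell_j(y)=\mathbb E[\xi^je^{y\xi-h\xi^2/2}]$. The output of the scalar channel has density $1-\rho_n+\rho_n\ell_0$ with respect to $\mathcal N(0,h)$. Also $f_h=\rho_n\ell_1/(1-\rho_n+\rho_n\ell_0)$. Hence

$$\Phi_n(h)=w\,\mathbb E_{y\sim\mathcal N(0,h)}\frac{\ell_1(y)^2}{1-\rho_n+\rho_n\ell_0(y)}\le\frac{w}{1-\rho_n}\,\mathbb E\big[\xi\xi'e^{h\xi\xi'}\big].$$

So for $w<w_c$, theorem 1 applies with some fixed $h$. The last expectation equals $e^h$ for the Bernoulli prior and $\sinh h$ for the Bernoulli-Rademacher prior. This gives the two stated values of $w_c$.

Let $g(W)=\mathbb E[X_1X_2\mid p(W)]$. Then $|g|\le b^2$ and $\mathbb E|g|\le b^2\rho_n^2$. Since $X_1=X_2=0$ with probability tending to one, $\mathbb E|g(W_0)|\to0$. By theorem 1, $\mathbb E|g(\widetilde W_0)|\to0$.

The inputs that produce $\widetilde W_x$ and $\widetilde W_0$ have a likelihood ratio with second moment $e^{h|x|^2}$. The Cauchy–Schwarz inequality thus gives $\mathbb E|g(\widetilde W_x)|\to0$. Using theorem 1 again, $\mathbb E|g(W_x)|\to0$, uniformly in $x$ and $p$. Therefore

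$$\mathbb Eg^2=\mathbb E[X_1X_2\,g]=o(\rho_n^2).$$

The mean-square error equals $\rho_n^2-\mathbb Eg^2$, which proves (a).

*Corollary 1(b).* Take any $h$ with $\Phi(h)<h$. The MMSE of $X_1X_2$ given the two scalar channels is $\rho^2-(\Phi(h)/\lambda)^2$. Conditional expectations of $X_1X_2$ are bounded, so theorem 1 gives

$$\liminf_n{\rm MMSE}_{s,d}\ge\rho^2-(\Phi(h)/\lambda)^2\ge\rho^2-(h/\lambda)^2 .$$

Now let $h$ tend to $h_*$ along such values.

*Corollary 3.* Let $P$ be the law of $W$, and take $D=\lfloor\sigma_n\rfloor$. As in lemma 2,

$$\Gamma_D(P)^2=\mathbb E\exp_D(O^2/2),\qquad O=\sqrt{\lambda_n/n}\,\langle X,X'\rangle .$$

The variable $O$ is a sum of independent centered terms bounded by $b^2\sqrt w/\sigma_n$, and its variance is $w<1$. Lemma 1 with $a=1$ and $k=0$ shows that $\Gamma_D(P)$ is bounded. Theorem 2 with $\epsilon=\sigma_n^{-c_0}$ completes the proof. $\square$
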